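\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{remark}
\newtheorem{para}{\bf}[section]
\theoremstyle{plain}
\newtheorem{thm}[para]{Theorem}
\newtheorem{lemma}[para]{Lemma}
\newtheorem{cor}[para]{Corollary}
\newtheorem{prop}[para]{Proposition}

\newcommand{\Qp}{{\mathbb Q_p}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Gm}{{\mathbb G_m}}
\newcommand{\Fpbar}{{\overline{\mathbb F}_p}}
\newcommand{\frX}{{\mathfrak X}}
\newcommand{\frZ}{{\mathfrak Z}}
\newcommand{\frb}{{\mathfrak b}}
\newcommand{\frg}{{\mathfrak g}}
\newcommand{\frh}{{\mathfrak h}}
\newcommand{\frn}{{\mathfrak n}}
\newcommand{\frt}{{\mathfrak t}}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cK}{{\mathcal K}}
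\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\bH}{{\bf H}}
\newcommand{\bB}{{\bf B}}
\newcommand{\bT}{{\bf T}}
\newcommand{\hG}{{\widehat G}}
\newcommand{\hS}{{\widehat S}}
\newcommand{\hT}{{\widehat T}}
\newcommand{\LG}{{{}^LG}}
\newcommand{\vep}{\varepsilon}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Spa}{\operatorname{Spa}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\WT}{{\rm WT}}
\newcommand{\dif}{{\rm dif}}
\newcommand{\rig}{{\rm rig}}
\newcommand{\unr}{{\rm unr}}
\newcommand{\tors}{{\rm tors}}

\begin{document}

\title[Global functions and blocks for reductive groups]{Global functions and blocks in the $p$-adic Langlands correspondence for reductive groups}
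\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a connected reductive group $G$ over a $p$-adic field $K$, let $\frX_G$ be the stack of $\LG$-valued $(\varphi,\Gamma)$-modules over the Robba ring. We prove that every global function on $\frX_G$ is, in a unique way, an analytic function of the infinitesimal character and the central character. There is no hypothesis on $G$ or on $p$. In particular, the connected components of $\frX_G$ are indexed by the characters of the torsion subgroup of the center of $G(K)$. For quasi-split $G$, the ring of functions is a Fr\'echet completion of the Bernstein center of the category of solid locally analytic representations of $G(K)$. These results were previously known for $\GL_n$. We also prove that the versal rings of $\frX_G$ are normal complete intersections, and that Tate's lifting theorem holds for affinoid families of $(\varphi,\Gamma)$-modules.
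\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The categorical $p$-adic Langlands program of Emerton, Gee and Hellmann \cite{EGH} leads one to compare the functions on a stack of $(\varphi,\Gamma)$-modules with the center of a category of locally analytic representations. We compute these functions for every connected reductive group $G$ over a finite extension $K$ of $\Qp$.

\subsection{Smooth representations, and locally analytic representations of \texorpdfstring{$\GL_n$}{GLn}}
In the smooth theory, the ring of functions on the stack of $L$-parameters maps to the Bernstein center of $G(K)$ \cite{FS}. For nontrivial quasi-split $G$ both rings have infinitely many idempotents, and in general the map is not an isomorphism.

The locally analytic center is much smaller. Le, Strauch and Wang \cite[Thm.~2.2.2]{LSW} identify the Bernstein center $\cC_{G(K)}$ of the category of solid locally $\Qp$-analytic representations with the center of the distribution algebra. By Kohlhaase \cite{Koh}, for sufficiently isotropic $G$ the latter sees only infinitesimal characters and central characters.

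The corresponding prediction on the Galois side for $\GL_n$ is \cite[Conj.~5.1.36]{EGH}: all global functions come from the Sen polynomial and the determinant. It is proved in \cite[Thm.~5.1.3]{LSW} under a reducedness assumption, using a description of the connected components which is established there for odd $p$. Mikami \cite{Mik} then removed the reducedness assumption. He proved that the stack of torsors under any linear algebraic group is a rigid analytic Artin stack, and that for $\GL_n$ it is a normal local complete intersection of the expected dimension.

For other groups, Pa\v sk\=unas and Quast \cite{PQ} have studied Galois deformation rings, and Conti, Moakher and Quast \cite{CMQ} the trianguline variety. We know of no earlier determination of the global functions or of the connected components for general $G$.

\subsection{Stacks of \texorpdfstring{$(\varphi,\Gamma)$}{(phi,Gamma)}-modules for reductive groups}
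Let $p$ be any prime and $G$ any connected reductive group over $K$. Its center $Z$ need not be connected. Choose a finite Galois extension $L/K$ splitting $G$, possibly wildly ramified, and put $\Delta=\Gal(L/K)$ and $\LG=\hG\rtimes\Delta$. The coefficient field $E$ is a finite extension of $\Qp$ containing a Galois closure of $L$. Let $\frX_G$ be the stack over $E$ of $\LG$-valued $(\varphi,\Gamma_K)$-modules, cf.~\ref{stack}.

Let $\WT_G$ be the rigid affine space of infinitesimal characters of $\Lie(G)\otimes_\Qp E$, and $\WT_Z$ that of linear forms on $\Lie(Z)\otimes_\Qp E$. Let $\cT_Z$ be the rigid space of continuous characters of $Z(K)$, and set
\[
\frZ_G=\WT_G\times_{\WT_Z}\cT_Z .
\]
In sec.~\ref{sec:central} we construct a morphism $(\theta,\omega):\frX_G\to\frZ_G$. For $\GL_n$ it is given by the Sen polynomial and the determinant.

\medskip
{\it Result on global functions and connected components.}

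\begin{thm}[Theorem \ref{thm:main}, Corollary \ref{cor:components}]\label{A}
Pullback along $(\theta,\omega)$ is an isomorphism
\[
\Gamma(\frZ_G,\cO)\xrightarrow{\ \simeq\ }\Gamma(\frX_G,\cO).
\]
The connected components of $\frX_G$ correspond under $\omega$ to the characters of the finite group $Z(K)_\tors$.
\end{thm}

For example, $\frX_G$ is connected when $G$ is adjoint, and has $|\mu_n(K)|$ components when $G={\rm SL}_n$. The proof does not use the case of $\GL_n$, and it includes $p=2$.

\medskip
{\it Result on the Bernstein center.}

\begin{cor}[Corollary \ref{cor:Bernstein}]
If $G$ is sufficiently isotropic, for instance quasi-split, then $\cC_{G(K)}$ embeds as a dense subalgebra of the Fr\'echet algebra $\Gamma(\frX_G,\cO)$. This embedding matches the blocks of solid locally analytic representations of $G(K)$ with the connected components of $\frX_G$.
\end{cor}

{\it Results on versal rings and on lifting.} The proof of Theorem \ref{A} needs two further theorems.

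\begin{thm}[Theorem \ref{thm:normal}]
Every versal ring of $\frX_G$ is a normal complete intersection of the expected dimension.
\end{thm}

For $\GL_n$ this is due to Mikami, who bounds the dimensions of stacks of parabolic reductions. Our argument is local. It finds a variety of Weil--Deligne type in the quadratic part of the obstruction map.

\begin{thm}[Theorem \ref{thm:lift}]
If $G\subset G_1$ are connected reductive groups with the same derived group, then $\frX_{G_1}\to\frX_G$ is surjective in the \'etale topology.
\end{thm}

This is what allows us to define $\omega$ in families when $Z$ is disconnected.

\medskip
{\it Method.} As in \cite{LSW}, we restrict a function $f$ to the parameters of a maximal torus $T$, and then study the symmetries of the restriction $f_T$.

To see that $f_T$ determines $f$, we first join every point to a parameter of $T$ (sec.~\ref{sec:comp}), using \cite{PQ}. By normality it remains to show that $f_T=0$ forces $f$ to vanish to infinite order along generic parameters of $T$. For this we use a family over the Grothendieck--Springer resolution, of the kind considered in \cite{BHS} and \cite{Wu}, together with a degree count. This takes the place of the density of trianguline points.

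The symmetries come from families over flag varieties. They imply that the distribution on $T(K)$ with Fourier transform $f_T$ is supported on $Z(K)$, which mirrors Kohlhaase's theorem. The final descent to $\frZ_G$ follows \cite[\S5]{LSW}.

\section{Preliminaries on \texorpdfstring{$(\varphi,\Gamma)$}{(phi,Gamma)}-modules}

\begin{para}{\it Notation.}
Both $\frX_G$ and $\frZ_G$ depend only on the inner class of $G$. So we assume until sec.~\ref{sec:Bernstein} that $G$ is quasi-split, and we let $T$ be a maximal torus of a Borel subgroup. The dual group $\hG\supset\widehat B\supset\hT$ is pinned over $\Z$, with Lie algebra $\widehat\frg=\widehat\frn^-\oplus\widehat\frt\oplus\widehat\frn$.

Define an $E$-group by $\bH(A)=\hG(L\otimes_\Qp A)^\Delta$, and define $\bB\supset\bT$ likewise. Thus $\bH\cong\hG^{[K:\Qp]}$ is dual to $\Res_{K/\Qp}G$. We write $\frh=\frn^-\oplus\frt\oplus\frn$ for its Lie algebra, $\frb=\frt\oplus\frn$, and $W$ for its Weyl group. An element $\lambda$ of $X=X_*(\bT)$ is an algebraic character of $\Res_{K/\Qp}T$, and gives a character $z^\lambda$ of $T(K)$. We have $\frt=\Hom_\Qp(\Lie T,E)$ and $\WT_G=(\frt/\!/W)^{\rm an}$. The derivative in $\frt$ of a character of $T(K)$ is called its {\it weight}.

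The letter $A$ denotes an affinoid $E$-algebra. The letter $k$ denotes a finite extension of $E$, which we enlarge whenever convenient. A {\it point} is an object over such a $k$. We write $\vep$ for the cyclotomic character, which has Sen weight $1$, and $L_n=L(\mu_{p^n})$ for $n\le\infty$.
\end{para}

\begin{para}\label{stack}{\it The stack.}
Let $\cR_A=\cR_{K,A}$ be the Robba ring. An object of $\frX_G(A)$ is an exact $E$-linear tensor functor $V\mapsto D(V)$ from algebraic representations of $\LG$ to $(\varphi,\Gamma_K)$-modules over $\cR_A$, together with an identification of its restriction to representations of $\Delta$ with $D_\rig(-\otimes_EA)$. Equivalently, it is a $\hG$-torsor over $\cR_{L,A}$ with a Frobenius structure and a commuting continuous action of $\Gal(L_\infty/K)$, where this group acts on $\hG$ through $\Delta$. Enlarging $L$ does not change $\frX_G$. We put $\ad D=D(\widehat\frg)$.

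A global function $f\in\Gamma(\frX_G)$ is a rule assigning to each $D\in\frX_G(A)$ an element $f(D)\in A$, compatibly with isomorphisms and base change. We will not use that $\frX_G$ is an Artin stack.
\end{para}

\begin{para}\label{facts}{\it Standard facts.} We use the following results from \cite{KPX} and \cite{Liu}.
\begin{enumerate}[(a)]
\item The ring $\cR_A$ is flat over $A$. The cohomology groups of a $(\varphi,\Gamma)$-module $\cM$ are finite $A$-modules, and $H^2$ commutes with base change. Over $k$, cup product makes $H^i(\cM)$ dual to $H^{2-i}(\cM^\vee(\vep))$, and the Euler characteristic is $-[K:\Qp]\operatorname{rk}\cM$.
\item Over $k$, the cohomology of $\cM/t^m$ is finite-dimensional and vanishes in degree $2$. That of $t^j\cM/t^{j+1}\cM$ is the $\Gamma$-cohomology of the $j$-th twist of the Sen module.
\item A module of rank one is $\cR_A(\delta)\otimes_A\mathcal L$ for a unique character $\delta:K^\times\to A^\times$ and a line bundle $\mathcal L$ \cite[6.2.14]{KPX}. Over $k$, the $(\varphi,\Gamma)$-modules with $\cM[1/t]\cong\cR_k[1/t]$ are the $\cR_k(\delta)$ with $\delta$ algebraic.
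\item The tensor functor $D_\rig$ is fully faithful on representations of $G_K$ on finite projective $A$-modules \cite[2.2.17]{KPX}.
\end{enumerate}
\end{para}

\begin{para}{\it Modifications and the Sen operator.}
Completing $D\in\frX_G(A)$ along the zeros of $t$ gives, for $n\gg0$, a Galois equivariant $\hG$-torsor $D^+_\dif$ over $(L_n\otimes_\Qp A)[[t]]$. A {\it lattice} in $D_\dif=D^+_\dif[1/t]$ is an extension of this torsor across $t=0$. Every Galois stable lattice is $(D')^+_\dif$ for a unique $D'\in\frX_G(A)$ with $D'[1/t]=D[1/t]$, compatibly with base change. This is Beauville--Laszlo gluing \cite[App.~A]{Wu}, applied to each $D(V)$. We call $D'$ a {\it modification} of $D$. If $D_\dif$ is trivialized, ``the lattice $g$'' means the translate of the standard lattice by the loop $g$.

The Sen operator $\Theta$ is an invariant section of the adjoint bundle of $D^+_\dif/t$. Its image under the Chevalley map is a point $\theta(D)$ of
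$(\widehat\frg/\!/\hG)(L\otimes_\Qp A)^\Delta=\WT_G(A)$.
For Galois representations this is the construction of \cite{DPS}.
\end{para}

\begin{para}\label{characters}{\it Tori.}
Let $S$ be a torus split by $L$, and let $\cT_S$ be the rigid space of characters of $S(K)$. A closed subgroup $\Lambda\subset S(K)$ is the product of a finite group and some $\Z_p^a\times\Z^b$, and it is a direct factor of an open subgroup of finite index. Hence a character $\Lambda\to A^\times$ extends to $S(K)$ after extracting finitely many roots of units, that is, over a finite \'etale cover of $\Sp A$.

For an abelian topological group $U$, Langlands' construction gives a homomorphism, functorial in $S$ and $U$,
\begin{equation}\label{LLC}
H^1_{\rm cont}(W_K,X^*(S)\otimes U)\longrightarrow\Hom_{\rm cont}(S(K),U).
\end{equation}
It is bijective if $U$ is divisible \cite{Lan,Bir}. We normalize it so that for $S=\Gm$ it agrees with \ref{facts}(c).
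\end{para}

\begin{prop}\label{prop:tori}
There is a morphism $\omega:\frX_S\to\cT_S$ which is multiplicative, functorial in $S$, and given by \eqref{LLC} on Galois cocycles. It has the following properties.
\begin{enumerate}[(i)]
\item The weight of $\omega(D)$ is the Sen operator of $D$. Modification by $\lambda(t)$ multiplies $\omega(D)$ by $z^\lambda$.
\item Every $\delta\in\cT_S(A)$ lifts to $\frX_S$ over a finite \'etale cover of $\Sp A$. If $A$ is local Artinian, any two lifts become isomorphic after enlarging the residue field.
\end{enumerate}
\end{prop}

\begin{proof}
By \ref{facts}(c), the restriction of $D\in\frX_S(A)$ to $L$ determines a $\Delta$-equivariant homomorphism $\chi:L^\times\to\hS(A)$. A power of $\chi(p)$ lies in the torus $\hS^{\Delta,\circ}$. So over a finite \'etale cover we can write $D=D'\otimes\unr(a)$, with $a\in\hS^{\Delta,\circ}$, such that the homomorphism $\chi'$ attached to $D'$ has $\chi'(p)$ of finite order. Then $\chi'$ extends to $G_L$.

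Each $D'(V)$ is a direct summand of the induction of its restriction to $L$. By \ref{facts}(d) it therefore comes from a representation of $G_K$. Thus locally $D'=D_\rig(\rho)$ for a cocycle $\rho$ of $G_K$ in $\hS$. Define $\omega(D)$ as the image of $\rho\cdot\unr(a)$ under \eqref{LLC}. Two choices of $a$ differ by a torsion element, whose unramified cocycle is a Galois cocycle. So $\omega(D)$ does not depend on the choice, and it descends to $A$.

For induced tori, (i) and the existence of lifts follow from Shapiro's lemma and the rank one case \cite[\S6.2]{KPX}. The general case follows by functoriality for $S\subset\Res_{L/K}S_L$, because characters extend by \ref{characters}, and so do algebraic characters. For uniqueness we may assume $\omega(D)=1$. Then $\chi=1$, we can take $a=1$, and $\rho$ is a coboundary by the bijectivity of \eqref{LLC} for $U=(A\otimes_k\overline E)^\times$.
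\end{proof}

We write $D(\delta)$ for the point of $\frX_S$ with character $\delta$ and, when $S=T$, also for its image in $\frX_G$. If $\phi$ is smooth, the Sen operator of $D(\phi)$ vanishes. Then $D(\phi)^+_\dif$ descends to its Galois invariants, and is a trivial equivariant torsor after enlarging $k$.

\begin{para}{\it Irreducible points.}
The modules $\cM[1/t]$ with coefficients in finite extensions of $E$ form a Tannakian category over $\overline E$, cf.~\cite{Ber}. For a point $D$ of $\frX_G$, let $\cG_D\subset\LG\times\Gm$ be the Tannaka group of the subcategory generated by the $D(V)[1/t]$ and by $\cR_k(\vep)[1/t]$. It surjects onto $\Delta$, since $H^0(D_\rig(V)[1/t])=V^\Delta$ for representations $V$ of $\Delta$. It surjects onto $\Gm$, since no nontrivial power of $\vep$ is algebraic.

We call $D$ {\it reducible} if $\cG_D$ normalizes a proper parabolic subgroup of $\hG$. This depends only on $D[1/t]$. We will repeatedly use the theorem of Borel and Tits \cite{BT}: a group of automorphisms of a reductive group which preserves a nontrivial connected unipotent subgroup also preserves a proper parabolic subgroup.
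\end{para}

\begin{lemma}\label{lem:irred}
Let $D$ be a point of $\frX_G$.
\begin{enumerate}[(i)]
\item There is a family over the affine line whose fibers away from $0$ are isomorphic to $D$, and whose fiber at $0$ comes from an irreducible point of $\frX_M$ for a standard Levi subgroup $M$. If $D$ is reducible then $M\ne G$.
\item If $D$ is irreducible, then $\cG_D$ is reductive, and $D\cong D_\rig(\rho)\otimes\unr(a)$ for a continuous $L$-homomorphism $\rho:G_K\to\LG(k)$ and some $a\in Z(\hG)^{\Delta,\circ}(k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Choose a minimal parabolic $\widehat P$ normalized by $\cG_D$. After conjugation it is standard and $\Delta$-stable, with Levi factor $\widehat M$. The resulting reduction of $D[1/t]$ to $\widehat P$ extends uniquely to $D$, because $\hG/\widehat P$ is projective and $\cR_{L,k}$ is a product of B\'ezout domains. Conjugation by a suitable cocharacter of $Z(\widehat M)^\Delta$ contracts $\widehat P$ onto $\widehat M$ and gives the family. The limit is irreducible for $M$ by the minimality of $\widehat P$.

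(ii) Reductivity follows from Borel--Tits. The slope filtration is functorial and compatible with tensor products \cite{Ked}. It therefore defines a $\cG_D$-stable tensor filtration on the representations of $\LG$, split by a rational cocharacter of $\hG$. The associated parabolic is normalized by $\cG_D$. So the cocharacter is central, and it is then fixed by $\Delta$. A twist by a suitable $\unr(a)^{-1}$ now makes every $D(V)$ \'etale.
\end{proof}

\section{Central characters in families}\label{sec:central}

Let $G\subset G_1$ be connected reductive groups with the same derived group, both split by $L$, and put $S=G_1/G$. Dually there is a central extension $1\to\hS\to\hG_1\to\hG\to1$. Any two lifts of an object of $\frX_G$ to $\frX_{G_1}$ differ by an object of $\frX_S$.

\begin{thm}\label{thm:lift}
Every $D\in\frX_G(A)$ lifts to $\frX_{G_1}$ over an \'etale cover of $\Sp A$.
\end{thm}

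Covers are meant in the adic sense, so non-classical points must be treated as well. We first lift along an isogeny after a finite extension of $K$. We then descend to $K$ as in the proof of Tate's theorem for Galois representations, cf.~\cite[\S2.1]{Pat}.

\begin{para}\label{approx}{\it Torsors on annuli.}
We use the following theorem \cite[5.8.14]{GR}. If $R$ is a $p$-torsion free $\cO_E$-algebra which is henselian along $p$, and $H$ is a linear algebraic group over $E$, then
\begin{equation}\label{GR}
H^1(R[1/p],H)\xrightarrow{\ \simeq\ }H^1(\widehat R[1/p],H),
\end{equation}
where $\widehat R$ is the $p$-adic completion. It applies to filtered colimits of $p$-adically complete rings without $p$-torsion.

For a small rational $r>0$, put $I=[r/p,r]$ and $J=[r/p,r/p]$. Let $\cR^I_A$ and $\cR^J_A$ be the rings of the corresponding closed annuli, as in \cite{KPX}. Restriction and $\varphi$ are two maps $\cR^I_A\to\cR^J_A$. Fix a geometric point $\Spa(C,C^+)\to\Spa(A,A^\circ)$, with $C$ a completed algebraic closure of the residue field. Then \eqref{GR} has two consequences.
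\begin{enumerate}[(a)]
\item We have $H^1(\cR^I_C,H)=\varinjlim H^1(\cR^I_{A'},H)$, where $A'$ runs over the affinoid \'etale neighborhoods of the point. The same holds for $J$. Indeed, the $p$-adic completion of $\varinjlim (A')^\circ$ is $C^+$.
\item If $H$ is connected reductive, then $H^1(\cR^I_C,H)$ is trivial. Indeed, $\cR^I_C$ is a product of principal ideal domains $C\langle u,v\rangle/(uv-c)$. Apply \eqref{GR} to the henselization of $\cO_C[u,v]/(uv-c)$. It shows that any torsor comes from a smooth affine algebraic curve over $C$. There it has a Borel reduction, by the theorems of Tsen and Steinberg. So it is trivial over a principal ideal domain.
\end{enumerate}
\end{para}

\begin{lemma}\label{lem:kummer}
Let $\ell$ be a prime and $\tau\in H^1(\cR^J_C,\mu_\ell)$.
\begin{enumerate}[(i)]
\item Let $\ell\neq p$, and let $K'/K$ be a finite extension whose extension of fields of norms has ramification index divisible by $\ell$. If $r$ is small enough in terms of $K'$, then $\tau$ becomes trivial over $K'$.
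\item Let $\ell=p$. After pulling back by some $\varphi^n$, which replaces $r$ by $r/p^n$, we have $\tau=\varphi^*\eta-\eta|_J$ for some $\eta\in H^1(\cR^I_C,\mu_p)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The class $\tau$ is that of a unit. On each circle a unit is $cu^j(1+h)$ with $|h|<1$, and it is an $\ell$-th power if $\ell\mid j$. Passing to $K'$ multiplies $j$ by the ramification index.

(ii) The completed colimit of the $\cR^{I/p^n}_{K,\Qp}$ along $\varphi$ is the ring of functions on a rational subset of the Fargues--Fontaine space $Y$ of $\widehat K_\infty^\flat$. Its base change to $C$ is perfectoid. By \cite[\S11.2]{SW}, the tilt is the ring $R^I$ of functions on the corresponding rational subset of $\Spa\widehat K_\infty^\flat\times\Spa C^\flat$, and $\varphi$ is the Frobenius of the first factor. This subset is a finite union of perfected annuli over $C^\flat$, so $\widehat K_\infty^\flat\otimes_{\mathbb F_p}C^\flat$ has dense image in $R^I$. The same holds for $J$. By \eqref{GR}, tilting, and Artin--Schreier theory,
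\[
\varinjlim_n H^1(\cR^{J/p^n}_C,\mu_p)\cong R^J/\{y^p-y: y\in R^J\},
\]
and likewise for $I$. Topologically nilpotent elements vanish in this quotient, so it is generated by the classes of tensors $x\otimes a$. Choose $b\in C^\flat$ with $b-b^p=a$. Then $x\otimes b^p$ lies in $R^I$, and
\[
(\varphi-1)(x\otimes b^p)=(x\otimes b)^p-x\otimes b^p\equiv x\otimes a .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lift}]
Choose a connected $\Delta$-stable subgroup $\hG'\subset\hG_1$ such that $\hG'\to\hG$ is an isogeny. Let $\Omega\subset\hS$ be its kernel.

{\it Step 1. The object $D$ lifts to $\hG'$ after a finite extension of $K$ and an \'etale cover of $\Sp A$.} We may assume $K=L$ and, by induction, $\Omega=\mu_\ell$. By quasi-compactness it suffices to work near one geometric point. By \ref{approx} we may assume that the torsor is trivial over $\cR^I_A$. Its Frobenius is then an element $\Phi\in\hG(\cR^J_A)$, whose lifts to $\hG'$ form a $\mu_\ell$-torsor $\tau$.

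If we twist the trivial $\hG'$-torsor by $\eta\in H^1(\cR^I_A,\mu_\ell)$, the obstruction to lifting $\Phi$ becomes $\tau+\eta|_J-\varphi^*\eta$. By Lemma \ref{lem:kummer} and \ref{approx}(a), we can make it vanish after extending $K$, decreasing $r$, and shrinking the neighborhood. Shrinking again, we trivialize the twisted $\hG'$-torsor. In the new trivialization $\Phi$ lifts to some $\Phi'\in\hG'(\cR^J_A)$.

The action of $\Gamma_K$ is given by a continuous cocycle $c_\gamma\in\hG(\cR^I_A)$. For $\gamma$ in a small open subgroup, $c_\gamma$ has a unique lift $c'_\gamma$ close to $1$. The cocycle relation for $c'_\gamma$ and its commutation relation with $\Phi'$ hold up to sections of $\mu_\ell$ close to $1$. So they hold exactly once the subgroup is small enough. These data on a fundamental annulus spread out under $\varphi$ to a $\hG'$-valued $(\varphi,\Gamma_{K'})$-module, for a finite cyclotomic extension $K'$, by \cite[2.2.7]{KPX}.

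{\it Step 2. Descent to $K$.} Let $D'$ be a lift to $\hG'$ over a finite Galois extension $K'/K$ containing $L$. Each Galois conjugate of $D'$ is another lift, so it differs from $D'$ by an $\Omega$-valued $(\varphi,\Gamma_{K'})$-module. By \ref{facts}(c), these finitely many modules become trivial after a finite extension of $K'$ and an \'etale cover. So we may assume that $D'$ is isomorphic, as a lift, to all its conjugates.

We may also assume that $\Sp A$ is connected and that $\Omega$ is constant over $A$. The automorphism group of the lift is then $\Omega$. The obstruction to a descent datum is thus a class in $H^2(\Gal(K'/K),\Omega)$. Since $G_K$ has strict cohomological dimension $2$,
\[
H^2(G_K,\hS(\overline E)_\tors)\cong H^3(G_K,X_*(\hS))=0 .
\]
The obstruction therefore vanishes after enlarging $K'$ and pushing out to $\hS[N]$ for some $N$. After adjoining $\mu_N$ to $A$, the pushout of $D'$ to $\hG_1$ descends to $K$.
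\end{proof}

\begin{para}\label{omega}{\it The morphism $\omega$.}
We can now follow Langlands' recipe for the central character \cite[10.1]{Bor}. Take $G_1=(G\times T)/Z$, whose center $Z_1\cong T$ is a torus. Given $D\in\frX_G(A)$, choose \'etale locally a lift to $\frX_{G_1}$. Push it out along $\hG_1\to\widehat Z_1$, apply Proposition \ref{prop:tori}, and restrict the resulting character of $Z_1(K)$ to $Z(K)$. A different lift changes the character of $Z_1(K)$ by a character of $S(K)$, which is trivial on $Z(K)$. So the restriction descends to an element $\omega(D)\in\cT_Z(A)$.

By Proposition \ref{prop:tori}(i), $\theta(D)$ and $\omega(D)$ have the same image in $\WT_Z$. This defines $(\theta,\omega):\frX_G\to\frZ_G$. By functoriality, $\omega(D(\delta))=\delta|_{Z(K)}$ for $\delta\in\cT_T$.
\end{para}

\section{On versal rings}

Any versal ring at a point $D$ is a power series ring over the minimal one. So the properties in the next theorem do not depend on the choice of versal ring.

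\begin{thm}\label{thm:normal}
Let $R$ be a versal ring at a point $D$ of $\frX_G$. Then $R$ is a normal complete intersection, and its embedding dimension exceeds its dimension by $\dim H^2(\ad D)$.
\end{thm}

\begin{para}{\it The deformation equation.}
Let $D\in\frX_G(A)$. Write $\Gamma_K=\Gamma_\tors\times\gamma^{\Z_p}$ and $N=(\ad D)^{\Gamma_\tors}$. The Herr complex $\cK^\bullet$ of $\ad D$ is $N\to N^2\to N$, with differentials
\[
dh=((\varphi-1)h,(\gamma-1)h),\qquad d(a,b)=(1-\gamma)a+(\varphi-1)b .
\]
Let $R$ be a finite $A$-algebra with a nilpotent ideal $I$. Since $\LG$ is smooth and we are in characteristic zero, a torsor with $\Gamma_\tors$-action has at most one lift from $\cR_{R/I}$ to $\cR_R$, up to isomorphism. Hence every lift of $D_{R/I}$ is obtained from $D_R$ by replacing $(\varphi,\gamma)$ with $(e^a\varphi,e^b\gamma)$, where $(a,b)\in\cK^1\otimes_AI$ satisfies
\[
\Psi(a,b):=\log\bigl(e^ae^{\varphi b}e^{-\gamma a}e^{-b}\bigr)=0 .
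\]
Conversely every solution gives a lift. Indeed, continuity of the action amounts to topological nilpotence of $\gamma-1$ on closed annuli, cf.~\cite[2.2.14]{KPX}, and this is stable under extensions. The linear part of $\Psi$ is $d$. On cocycles its quadratic part is $\frac12([a,\varphi b]-[b,\gamma a])$, which is half the cup product square formed with the Lie bracket.

A {\it finite model} for $D$ is a map $d:C^1\to C^2$ of finite free $A$-modules, with maps $\iota:C^i\to\cK^i$ commuting with $d$, such that
\begin{equation}\label{model}
\cK^0\oplus C^1\xrightarrow{(h,c)\mapsto(dh+\iota c,\,-dc)}\cK^1\oplus C^2\xrightarrow{\ d+\iota\ }\cK^2\longrightarrow0
\end{equation}
is exact. Finite models exist because $H^1$ and $H^2$ are finitely generated. As $\cK^2$ is flat, \eqref{model} remains exact after tensoring with any $A$-module.
\end{para}

The following is Kuranishi's construction, relative to $A$. Convergent versions appear in \cite{Mik}.

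\begin{lemma}\label{lem:kur}
Let $A$ be smooth, fix a finite model, and let $x$ be coordinates on $C^1$. There are power series $\xi\in\cK^1[[x]]$ and $F\in C^2[[x]]$ without constant term, with linear terms $\iota$ and $d$, such that $\Psi(\xi)=\iota F$. For any such pair, $\xi$ defines a formal family $\cD$ over $\cB=A[[x]]/(F)$, and the following hold.
\begin{enumerate}[(i)]
\item For every $s\in\Sp A$, the completion $\widehat\cB_s$ is a versal ring at $D_s$.
\item If $A=k$, the cokernel of the Jacobian matrix of $F$ over $\cB/(x)^n$ is $H^2(\ad\cD_{\cB/(x)^n})$.
\end{enumerate}
\end{lemma}

\begin{proof}
In degree $n$ the equation prescribes $d\xi_n-\iota F_n$ in terms of lower degrees. It can be solved by the surjectivity in \eqref{model}.

(i) Let $R'\to R$ be a small extension of local Artinian algebras, with kernel $I$. Let $D'$ be a lift to $R'$ of the pullback of $\cD$ along a map $\widehat\cB_s\to R$. Lift $A\to R$ to $R'$ by smoothness, and lift the image of $x$ to $x'$. Then $D'$ is given by $\xi(x')+\epsilon$ with $\epsilon\in\cK^1\otimes I$, and
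\[
0=\Psi(\xi(x')+\epsilon)=\iota F(x')+d\epsilon,\qquad F(x')\in C^2\otimes I .
\]
By \eqref{model} tensored with $I$, we can write $\epsilon=dh+\iota c$ with $F(x')=-dc$. Thus $F(x'+c)=0$, and $\xi(x'+c)$ differs from $\xi(x')+\epsilon$ by $dh$. So $x'+c$ defines a lift $\widehat\cB_s\to R'$ which induces $D'$.

(ii) The derivative of $\Psi$ at $\xi$ is the second Herr differential of $\ad\cD$, up to the automorphism of $\cK^1\otimes\cB/(x)^n$ given by the derivative of $\exp$. Differentiating $\Psi(\xi)=\iota F$ therefore gives a complex of the shape \eqref{model} for $\ad\cD$, with the Jacobian in place of $d:C^1\to C^2$. Its terms are free over $\cB/(x)^n$, and it is exact modulo $(x)$. Hence it is exact, which identifies the two cokernels.
\end{proof}

The next lemma is familiar from moduli of Weil--Deligne representations, cf.~\cite{BG}.

\begin{lemma}\label{lem:graded}
Let $V=\bigoplus_{j\in\Z}V_j$ be the Lie algebra of a reductive group over $\overline E$, graded by the eigenspaces of $\ad e$ for some $e\in V$. Then the components of the bracket $V_0\times V_1\to V_1$ form a regular sequence and generate a radical ideal.
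\end{lemma}

\begin{proof}
The connected centralizer of $e$ has finitely many orbits on $V_1$ \cite{Vin}. Over each orbit, the locus $\{(u,v):[u,v]=0\}$ is a vector bundle of total dimension $\dim V_0$. So the zero scheme is a complete intersection, and it suffices to find a smooth point over each orbit.

Given $v\in V_1$, complete it to an $\mathfrak{sl}_2$-triple with semisimple element $h\in V_0$, taking $h=0$ if $v=0$. Put $u=h/2-e$, so that $[u,v]=0$. The operator $\ad u$ on $V_1$ is invertible except on the part of $h$-weight $2$, and that part lies in $[V_0,v]$. Hence the differential of the bracket at $(u,v)$ is surjective.
\end{proof}

\begin{prop}\label{prop:red}
Theorem \ref{thm:normal} holds if $\cG_D$ is reductive.
\end{prop}

\begin{proof}
Put $\cM=\ad D$ and $V_j=\Hom_{\varphi,\Gamma}(\cR_k(\vep^j),\cM[1/t])$. Over $\overline E$, the sum $\bigoplus V_j$ is the Lie algebra of the centralizer in $\hG$ of the reductive group $\ker(\cG_D\to\Gm)$. This centralizer is reductive. The grading is defined by the image in $\widehat\frg$ of an invariant element of $\Lie\cG_D$ lifting $1\in\Lie\Gm$. So Lemma \ref{lem:graded} applies.

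Since $\cM[1/t]$ is semisimple, $\Hom(\cM[1/t],\cR_k(\vep^j)[1/t])=V_j^\vee$. Choose $m\geq1$ so large that $\Hom(t^m\cM,\cR_k(\vep^j))=V_j^\vee$ for $j=0,1$, and $\Hom(t^{-m}\cM,\cR_k(\vep))=0$. By duality,
\[
H^2(t^m\cM)=V_1,\qquad H^2(t^{-m}\cM)=0 .
\]

{\it Step 1. A presentation.} Take $C^1=H^1(t^m\cM)\oplus H^1(\cM/t^m)$, with coordinates $(x,y)$, and $C^2=H^2(t^m\cM)$. Let $d$ be the connecting map. Choose $\iota$ by lifting cohomology classes to cochains, compatibly with $d$, using cochains of $t^m\cM$ for classes of $t^m\cM$. This is a finite model, by the long exact sequence and the vanishing of $H^2(\cM/t^m)$.

In Lemma \ref{lem:kur} we can arrange that $\xi$ modulo $t^m$ depends only on $y$. Indeed, $t^m\cM$ is a Lie ideal. So by induction the equation for the coefficient of a monomial involving $x$ lies in the Herr complex of $t^m\cM$, and it can be solved there. We obtain a versal ring $R=k[[x,y]]/(F)$, and the leading term of $F(x,0)$ is the quadratic map $\frac12[x,x]\in H^2(t^m\cM)$.

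{\it Step 2. A reduced slice.} Choose $n$ such that $V_j\otimes t^n\cR_k(\vep^j)\subset t^m\cM$ for $j=0,1$. We have $\dim H^1(\cR_k)=[K:\Qp]+1$ and $\dim H^1(\cR_k/t^n)=[K:\Qp]$. So some $a\in H^1(t^n\cR_k)$ has nonzero image in $H^1(\cR_k)$. Moreover $H^1(t^n\cR_k(\vep))=H^1(\cR_k(\vep))$ by \ref{facts}(b). By duality there is $b$ in this group with $a\cup b\neq0$ in $H^2(\cR_k(\vep))$.

The map $(u,v)\mapsto u\otimes a+v\otimes b$ embeds $V_0\times V_1$ in $H^1(t^m\cM)$, as one sees by projecting $t^m\cM$ to $V_j\otimes\cR_k(\vep^j)$. The same projection for $j=1$ shows that on this subspace $\frac12[x,x]$ is a fixed nonzero multiple of $[u,v]\in V_1$.

Let $y'$ consist of $y$ and of a basis of the linear forms in $x$ vanishing on this subspace. By Lemma \ref{lem:graded}, the initial forms of the equations of $\overline R=R/(y')$ form a regular sequence generating a radical ideal. So the associated graded ring of $\overline R$ is reduced, and hence so is $\overline R$. It also follows that $(F,y')$ is a regular sequence. Thus $R$ is a complete intersection with
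\[
\dim R=\dim k[[y']]+\dim\overline R .
\]
The assertion on the embedding dimension follows, since $\operatorname{coker}d=H^2(\cM)$.

{\it Step 3. The singular locus.} Let $\Sigma\subset\Spec R$ be the locus where the Jacobian of $F$ is not surjective. It contains the singular locus. As $\overline R$ is reduced, the Jacobian criterion shows that $\Sigma\cap\Spec\overline R$ has dimension less than $\dim\overline R$. We claim that a nonzero $g\in k[[y]]$ vanishes on $\Sigma$. This gives $\dim\Sigma\le\dim R-2$, so that $R$ is normal by Serre's criterion.

Modulo $t$, the series $\xi$ defines a deformation of $D/t$ over $k[[y]]$. Let $P(Y)\in k[[y]][Y]$ be the norm from $K\otimes_\Qp k[[y]]$ of the characteristic polynomial of its Sen operator on the adjoint module. Put $g=\prod_{j=1}^mP(j)$. Let $\cM'$ be the adjoint module over an Artinian quotient of $R$. By d\'evissage $H^2(t^{-m}\cM')=0$, so $H^2(\cM')$ is a quotient of $H^1(t^{-m}\cM'/\cM')$. By \ref{facts}(b) and Cayley--Hamilton, $P(j)$ kills the cohomology of $t^{-j}\cM'/t^{1-j}\cM'$. Hence $g$ kills $H^2(\cM')$, and $g$ vanishes on $\Sigma$ by Lemma \ref{lem:kur}(ii).

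It remains to see that $g\ne0$. The map $H^1(\cM/t^m)\to H^1(\cM/t)$ is surjective and $H^2(\cM/t)=0$. By the proof of Lemma \ref{lem:kur}(i), our deformation of $D/t$ is therefore versal. The Sen operator $\Theta$ of $D$ is an invariant element of $\cM/t$, so $(0,s\Theta)$ solves $\Psi=0$ modulo $t$ over $k[[s]]$. This deformation has Sen operator $(1+s/\log\vep(\gamma))\Theta$, whose adjoint action has no nonzero constant eigenvalue. So $g$ has nonzero image in $k[[s]]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:normal}]
Restrict the family of Lemma \ref{lem:irred}(i) to $A=k\langle s\rangle$, and form $\cB=A[[x]]/(F)$. This ring is excellent \cite{Val}. The theorem holds at $D_s$ if and only if, at the closed point $s$, the sequence $F$ is regular and $\cB$ is normal. These are open conditions on $\Spec\cB$. They hold at $s=0$ by Lemma \ref{lem:irred}(ii) and Proposition \ref{prop:red}. So they hold at some $s\neq0$, where $D_s\cong D$.
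\end{proof}

Call two points {\it linked} if they are related by the equivalence relation generated by being fibers of one family over a smooth connected affinoid. All fibers of a family over a connected rigid space are linked. Indeed, two points of such a space are joined by a chain of affinoid curves \cite[6.1.1]{dJ}, which we may normalize.

\begin{cor}\label{cor:identity}
Let $f\in\Gamma(\frX_G)$. If $f$ vanishes in a versal ring at $D$, then it does so at every point linked to $D$. If it vanishes in the versal rings at all points, then $f=0$.
\end{cor}

\begin{proof}
Let $A$ be smooth and connected, with a family over it. The ring $\cB$ of Lemma \ref{lem:kur} is noetherian and $(x)$-adically complete, with $\cB/(x)=A$. Its completions at maximal ideals are normal and its spectrum is connected. So it is a domain, and it embeds in each $\widehat\cB_s$. Applying this to $f(\cD)\in\cB$ proves the first assertion. For the second, $f$ vanishes on all objects over Artinian algebras, hence on all objects by Krull's intersection theorem.
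\end{proof}

\section{On connected components}\label{sec:comp}

\begin{thm}\label{thm:linked}
Every point of $\frX_G$ is linked to $D(\delta)$ for some character $\delta$ of $T(K)$.
\end{thm}

We begin with a lemma on residual parameters. For tame groups, the factorization of semisimple residual parameters through tori is due to Lin \cite{Lin}, and Aoki \cite{Aok} used it to construct lifts with prescribed abelianization. The argument below allows wild ramification. Let $P_K\subset I_K\subset G_K$ be the wild inertia and inertia groups.

\begin{lemma}\label{lem:residual}
Let $G_K$ act through a finite quotient on a connected reductive group $H$ over $\Fpbar$, preserving no proper parabolic subgroup. Then $G_K$ preserves a maximal torus, and $I_K$ preserves a Borel subgroup containing it.
\end{lemma}

\begin{proof}
All fixed point groups are given their reduced structure. By Borel--Tits, $G_K$ preserves no nontrivial connected unipotent subgroup. So $H_1=(H^{P_K})^\circ$ is reductive. The group $I_K$ acts on $H_1$ through a cyclic group of order prime to $p$, hence preserves a Borel pair of $H_1$ \cite[7.5]{St}. The sum $\lambda$ of the positive coroots of this pair is fixed by $I_K$, and $Z_{H_1}(\lambda)$ is a torus.

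We claim that $Z_H(\lambda)$ is a torus as well. The number of its Borel subgroups over a large finite field is prime to $p$, so $P_K$ preserves one of them. Let $U$ be its unipotent radical, and suppose $U\ne1$. The $p$-torsion of the center of $U$ is an infinite $\mathbb F_p$-vector space, on which a finite $p$-group has infinitely many fixed points. Then $(U^{P_K})^\circ$ is a nontrivial unipotent subgroup of the torus $Z_{H_1}(\lambda)$, which is absurd. Thus $\lambda$ is regular in $H$.

Finally, $G_K$ acts on $H_2=(H^{I_K})^\circ$ through a cyclic group, so it preserves a Borel subgroup of $H_2$ \cite[7.2]{St}. The unipotent radical of this Borel subgroup must be trivial, so $H_2$ is a torus. It contains the image of $\lambda$. Take the maximal torus $Z_H(H_2)$ and the Borel subgroup defined by $\lambda$.
\end{proof}

\begin{para}\label{PQ}{\it Input from Galois deformation theory.}
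Suppose that $Z$ is a torus. Then $\hG_{\rm der}$ is simply connected and $\hG/\hG_{\rm der}=\widehat Z$. For a parameter $\rho$, let $\rho^{\rm ab}$ be its projection to ${}^LZ$. By \cite[Thms.~1.1, 1.2]{PQ}, for all $p$ the framed deformation rings $R^\square_{\overline\rho}$ and $R^\square_{\overline\rho^{\rm ab}}$ are flat over $\Z_p$ with normal generic fibers, and the natural map between them induces a bijection on irreducible components.

Consequently two lifts $\rho,\rho'$ of $\overline\rho$ with $\rho^{\rm ab}=(\rho')^{\rm ab}$ lie on the same irreducible component. The rigid generic fiber of this component is connected, by \cite[7.4.1]{dJ} applied to its normalization. So $D_\rig(\rho)$ and $D_\rig(\rho')$ are linked.
\end{para}

\begin{proof}[Proof of Theorem \ref{thm:linked}]
We use induction on the semisimple rank, and may assume that $G$ is not a torus. By Theorem \ref{thm:lift}, applied to the group $G_1$ of \ref{omega}, we may assume that $Z$ is a torus. By Lemma \ref{lem:irred}(i) and induction, it suffices to link each point to a reducible one. By Lemma \ref{lem:irred}(ii), it suffices to do so for $D_\rig(\rho)$, where $\rho:G_K\to\LG(k)$.

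{\it Step 1. The residual parameter.} The compact group $\rho(G_K)$ fixes a rational point of the enlarged building of $\hG(k)$. After enlarging $k$, this point is conjugate to the standard hyperspecial point. So we may assume that $\rho$ has values in $\LG(\cO_k)$.

Choose a minimal parabolic normalized by $\overline\rho$, and conjugate it to a standard one with Levi factor $\widehat M$. Now conjugate $\rho$ by $\nu(\pi)$, where $\nu$ is a contracting cocharacter of $Z(\widehat M)^\Delta$ and $\pi\in\overline E$ has small positive valuation. Then $\rho$ is still integral, and $\overline\rho$ has values in ${}^LM$ and normalizes no proper parabolic of $\widehat M$. By Lemma \ref{lem:residual}, after one more conjugation,
\[
\overline\rho(G_K)\subset N(\hT)\rtimes\Delta,\qquad\overline\rho(I_K)\subset\hT\rtimes\Delta .
\]

{\it Step 2. A reducible parameter with the same torus.} The cocycle in $N(\hT)/\hT$ defined by $\overline\rho$ is trivial on $I_K$. So its value at a Frobenius element $\sigma$ is fixed by $I_K$. The Tits lift $n$ of this value is also fixed by $I_K$, and it lies in the finite Tits group. Hence there is an $L$-homomorphism $r:G_K\to\LG(\Z)$ with finite image such that $r(\sigma)=n\rtimes\sigma$ and $r(g)=1\rtimes g$ for $g\in I_K$.

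Over $\overline E$, the group $(\hG^{I_K})^\circ$ contains a principal unipotent element, so it is not a torus. The automorphism $r(\sigma)$ preserves one of its Borel subgroups \cite[7.2]{St}, and hence a nontrivial connected unipotent subgroup. By Borel--Tits, $D_\rig(r)$ is reducible.

Let $S$ be the torus whose dual is $\hT$, with $G_K$ acting through conjugation by $r$. After enlarging $L$ and $E$, the map $s\rtimes g\mapsto s\,r(g)$ is a homomorphism ${}^LS\to\LG$. It induces a morphism $j:\frX_S\to\frX_G$. The surjection $\hS\to\widehat Z$ has connected kernel, so it is dual to an embedding $Z\subset S$.

{\it Step 3. A lift through $S$.} We have $\overline\rho=\overline c\cdot r$ for a cocycle $\overline c$ with values in $\hS(\Fpbar)$. Let $c$ be its Teichm\"uller lift, and let $U=1+\mm_{\overline E}$, a divisible group. Then $\rho^{\rm ab}$ differs from $(cr)^{\rm ab}$ by a cocycle with values in $X^*(Z)\otimes U$. Characters $Z(K)\to U$ extend to $S(K)$, and coboundaries lift. So by \eqref{LLC} this cocycle lifts to a cocycle $c'$ of $W_K$ with values in $X^*(S)\otimes U$. Its values lie in a profinite subgroup, so it extends to $G_K$.

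Now $\rho'=c'cr$ lifts $\overline\rho$ and $(\rho')^{\rm ab}=\rho^{\rm ab}$. By \ref{PQ}, $D_\rig(\rho)$ is linked to $D_\rig(\rho')$, which is $j(D(\chi))$ for a character $\chi$ of $S(K)$.

{\it Step 4. Conclusion.} The group $S(K)_\tors$ is a finite subgroup of the torus $\Res_{K/\Qp}S$. So $\chi$ agrees on it with an algebraic character $z^\lambda$. Then $\chi$ and $z^\lambda$ lie in one component of $\cT_S$, and $D(\chi)$ is linked to $D(z^\lambda)$ by Proposition \ref{prop:tori}(ii). By Proposition \ref{prop:tori}(i), $j(D(z^\lambda))$ is a modification of $D_\rig(r)$. It is therefore reducible.
\end{proof}

\section{Global functions on \texorpdfstring{$\frX_G$}{the stack}}

\begin{thm}\label{thm:main}
The map $(\theta,\omega)^*:\Gamma(\frZ_G)\to\Gamma(\frX_G)$ is an isomorphism.
\end{thm}

\begin{para}\label{descent}{\it Restriction to the torus.}
We will twice use the following form of descent. Suppose that a morphism to a reduced rigid space $Y$ has a section over a finite \'etale cover of each affinoid open of $Y$. Then a function whose value at each point depends only on its image in $Y$ defines an analytic function on $Y$. Indeed, the descent condition can be checked at points, as the spaces involved are reduced.

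By Proposition \ref{prop:tori}(ii), each $f\in\Gamma(\frX_G)$ thus defines a function $f_T\in\Gamma(\cT_T)$ with $f_T(\delta)=f(D(\delta))$.
\end{para}

\begin{para}\label{good}{\it Good points.}
Call a smooth character $\phi$ of $T(K)$ {\it generic} if $\phi\circ N_{L/K}\circ\alpha^\vee\notin\{1,|\cdot|_L^{\pm1}\}$ for every coroot $\alpha^\vee$ of $G_L$. For generic $\phi$ and $D=D(\phi z^\lambda)$, restriction to $L$ and \ref{facts} give
\begin{equation}\label{vanishing}
H^0(D(\widehat\frn^\pm)[1/t])=0,\qquad H^2(t^i\ad D)=0\ \ (i\in\Z),\qquad \dim H^1(D(\widehat\frn^\pm))=\dim\frn ,
\end{equation}
where $\widehat\frn^+=\widehat\frn$. In particular the versal rings at $D$ are power series rings. We call $\phi z^\lambda$ {\it good} if $\phi$ is generic and $\lambda\in X$ is regular.

The good characters with $\lambda$ antidominant are Zariski dense in every small polydisc around a locally algebraic character $\phi_0z^{\lambda_0}$. To see this, write $T(K)=T_0\times\Z^r$ with $T_0$ compact. The weight is a local coordinate on the space of characters of $T_0$. For sufficiently divisible $N$, the characters $\phi_0z^{\lambda}|_{T_0}$ with $\lambda\in\lambda_0+NX$ lie in a given neighborhood. The regular antidominant $\lambda$ among them are $p$-adically dense in $\lambda_0+NX\otimes\Z_p$. For each of these, genericity excludes only finitely many hypersurfaces in $\mathbb G_m^r$, because $N_{L/K}(\alpha^\vee(p))\notin T_0$.

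Every component of $\cT_T$ contains a smooth character. So the good characters are Zariski dense in $\cT_T$.
\end{para}

\begin{prop}\label{prop:inj}
If $f\in\Gamma(\frX_G)$ and $f_T=0$, then $f=0$.
\end{prop}

\begin{proof}
Suppose $f\neq0$. By Theorem \ref{thm:linked} and Proposition \ref{prop:tori}(ii), every point is linked to a good one. By Corollary \ref{cor:identity}, $f$ is then nonzero in the versal ring at some good point. Let $m$ be the least order of vanishing of $f$ in the versal rings at good points. Since $f_T=0$, we have $1\le m<\infty$.

{\it Step 1. The order along the torus.} Let $\Sp A\subset\cT_T$ be a small polydisc around a good character. It carries a family in $\frX_T$, whose image in $\frX_G$ has a finite model with $C^2=0$. So $f$ gives an element of $\cB=A[[x]]$. Its coefficients in degrees less than $m$ vanish at all good points of $\Sp A$, hence are zero. Thus $f\in(x)^m$. By versality and Proposition \ref{prop:tori}(ii) we obtain:
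\begin{enumerate}[(a)]
\item If $D'$ is a deformation of a good point over a local Artinian ring, and $D'$ comes from a deformation in $\frX_T$ modulo an ideal $I$, then $f(D')\in I^m$.
\end{enumerate}
If $f$ has order exactly $m$ at the center of the polydisc, some coefficient of degree $m$ is nonzero. So by \ref{good} there is a good point $D=D(\phi z^\lambda)$ with $\lambda$ antidominant at which $f$ has order exactly $m$. Fix it. The leading form of $f$ at $D$ is a nonzero polynomial $Q$ of degree $m$ on
\[
H^1(\ad D)=H^1(D(\widehat\frn^-))\oplus H^1(D(\widehat\frt))\oplus H^1(D(\widehat\frn)).
\]
The tangent space of the polydisc maps onto the middle summand, so:
\begin{enumerate}[(a)]\setcounter{enumi}{1}
\item The form $Q$ is invariant under translation by $H^1(D(\widehat\frt))$.
\end{enumerate}

{\it Step 2. A family over the Grothendieck--Springer resolution.} Let $R$ be the ring of the $m$-th infinitesimal neighborhood of $0$ in $\frh_k$, and let $\nu\in\frh\otimes R$ be the tautological element. Let $\mathcal P$ be the trivial $\hG$-torsor over $(L_n\otimes R)[[t]]$, with Galois action given by the cocycle $g\mapsto\exp(\nu\log\vep(g))$. It deforms $D(\phi)^+_\dif$.

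Since $H^2(t\ad D(\phi))=0$, a solution of $\Psi=0$ for $D(\phi)$ lifts along any small extension, compatibly with any given lift modulo $t$. Apply this first to $T$, over the neighborhood of $0$ in $\frt$, and then to $G$. We obtain a deformation $\cD$ of $D(\phi)$ over $R$ and an isomorphism $\cD^+_\dif/t\cong\mathcal P/t$, both induced from $\hT$ over $\frt$. The isomorphism lifts uniquely to $\cD^+_\dif\cong\mathcal P$, because the graded pieces $t^j\ad\mathcal P/t^{j+1}\ad\mathcal P$ with $j\geq1$ have no Galois cohomology.

Consider
\[
\widetilde\frh=\{(g\bB,\nu)\in\bH/\bB\times\frh:\ {\rm Ad}(g^{-1})\nu\in\frb\},
\]
a vector bundle over $\bH/\bB$. As $\lambda$ is antidominant, $\bB$ preserves the lattice $\lambda(t)$. So on the $m$-th infinitesimal neighborhood of the zero section, the lattice $g\lambda(t)$ in $\mathcal P[1/t]$ is well defined and Galois stable. Let $\widetilde\cD$ be the corresponding modification of $\cD$. By GAGA,
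\[
f(\widetilde\cD)=f_0+f_1+\dots+f_m ,
\]
where $f_i$ is a regular function on $\widetilde\frh$ which is homogeneous of degree $i$ along the fibers.

{\it Step 3. We have $f_i=0$ for $i<m$.} Let $w\in W$. On $\{w\bB\}\times\frt$ the family $\widetilde\cD$ comes from $\frX_T$, and it deforms the good point $D(\phi z^{w\lambda})$. By (a), at the point $(w\bB,0)$ the function $f(\widetilde\cD)$ lies in the $m$-th power of the ideal of $\{w\bB\}\times\frt$. This ideal is homogeneous along the fibers. So each $f_i$ vanishes to order at least $m$ along $\{w\bB\}\times\frt$.

The map $\widetilde\frh\to\frh$ is proper, and it is finite \'etale of degree $|W|$ over the regular semisimple locus. So the norm of $f_i$ is a homogeneous polynomial of degree $i|W|$ on $\frh$. The fiber over a regular element $\nu\in\frt$ consists of the points $(w\bB,\nu)$. Hence the norm vanishes at $\nu$ to order at least $m|W|$. For $i<m$ this exceeds its degree, so the norm is zero. As $\widetilde\frh$ is integral, $f_i=0$.

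{\it Step 4. The contradiction.} The fiber of $\widetilde\cD$ at $(\bB,0)$ is $D$. Let
\[
\kappa:\frn^-\oplus\frb\longrightarrow H^1(\ad D)
\]
be the tangent map there, where $\frn^-$ is the tangent space of the zero section. By Step 3, $Q\circ\kappa$ is the restriction of $f_m$ to the fiber $\frb$. So it is invariant under translation by $\frn^-$.

On $\frn^-$, the map $\kappa$ is up to sign the composite
\[
\frn^-\hookrightarrow H^0\bigl(D(\widehat\frn^-)[1/t]/D(\widehat\frn^-)\bigr)\longrightarrow H^1(D(\widehat\frn^-)).
\]
The first arrow is injective because $\lambda$ is positive on the negative roots. By \eqref{vanishing} the composite is an isomorphism. Next, the map $H^1(\ad D)\to H^1(\Gal(L_\infty/K),\ad D_\dif)=\frh_k$ respects the triangular decompositions, and it sends $\kappa(\nu)$ to $\nu$ for $\nu\in\frb$. So the component $\frn\to H^1(D(\widehat\frn))$ of $\kappa$ is injective, and it is bijective by \eqref{vanishing}.

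Thus the image of $\kappa$ and $H^1(D(\widehat\frt))$ together span $H^1(\ad D)$. With (b), this shows that $Q$ is invariant under translation by $H^1(D(\widehat\frn^-))$. Hence $Q$ is a polynomial on $H^1(D(\widehat\frn))$ alone.

Finally, $Q$ is invariant under the automorphisms of $D$. The sum of the positive coroots of $\hG$ gives a homomorphism $\Gm\to\hT^\Delta\subset{\rm Aut}(D)$, which acts on $H^1(D(\widehat\frn))$ with positive weights. So $Q$ is constant, contradicting $m\geq1$.
\end{proof}

\begin{para}{\it Symmetries.}
Call $\nu\in\frt_k$ {\it integral} if $\beta(\nu)\in\Z$ for all roots $\beta$ of $\bH$. Then $w\nu-\nu\in X$ for all $w\in W$. It is important to allow integral weights outside $X$, already for $G={\rm PGL}_2$.
\end{para}

\begin{lemma}\label{lem:sym}
If $\delta$ has integral weight $\nu$, then $f_T(\delta)=f_T(\delta z^{w\nu-\nu})$ for all $f\in\Gamma(\frX_G)$ and $w\in W$.
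\end{lemma}

\begin{proof}
The weight $\nu$ projects to a cocharacter $\overline\nu$ of the adjoint torus of $\bH$. By Proposition \ref{prop:tori}, the pushout of $D(\delta)^+_\dif$ to the adjoint group of $\hG$ is the lattice $\overline\nu(t)$ in a trivial equivariant torsor. The automorphism group of a $\hG$-torsor depends only on this pushout. So the automorphism group of $D(\delta)_\dif$ is equivariantly the loop group of $\hG$, and the stabilizer of $D(\delta)^+_\dif$ is the conjugate of the positive loop group by $\overline\nu(t)$.

In particular $\bH$ acts on $D(\delta)_\dif$, commuting with the Galois action, and a Borel subgroup of $\bH$ preserves $D(\delta)^+_\dif$. The lattices $g\cdot D(\delta)^+_\dif$ therefore define a family of modifications over the flag variety of $\bH$. The function $f$ is constant on this family. For a representative $\dot w$ of $w$ we have
\[
\dot w=(w\nu-\nu)(t)\cdot\overline\nu(t)\,\dot w\,\overline\nu(t)^{-1}.
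\]
So the fiber at $\dot w$ is $D(\delta z^{w\nu-\nu})$, while the fiber at $1$ is $D(\delta)$.
\end{proof}

\begin{lemma}\label{lem:support}
Let $f\in\Gamma(\frX_G)$. Then $f_T(\phi\delta)=f_T(\delta)$ for all $\delta$ and all smooth characters $\phi$ which are trivial on $Z(K)$.
\end{lemma}

\begin{proof}
Write $T(K)=T_0\times\Z^r$. Expand $f_T$ as a Laurent series on $\mathbb G_m^r$, and apply the inverse Amice transform to each coefficient. This gives locally analytic distributions on all the cosets $lT_0$. We denote them collectively by $\mu$, so that
\[
f_T(\delta)=\sum_{l\in\Z^r}\int_{lT_0}\delta\,d\mu .
\]
It suffices to show that $\mu$ vanishes near each $x_0\in T(K)\setminus Z(K)$.

Let $\delta$ have integral weight $\nu$, and apply Lemma \ref{lem:sym} to $\phi\delta$ for all smooth $\phi$. Compare Laurent coefficients, and use Fourier inversion on the finite quotients of $T_0$. This gives, for every compact open $U\subset T(K)$,
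\begin{equation}\label{local}
\int_U\delta\,d\mu=\int_U\delta z^{w\nu-\nu}\,d\mu .
\end{equation}

The coroots $\beta^\vee$ of $\bH$ are the roots of $\Res_{K/\Qp}G$. So $z^{\beta^\vee}(x_0)\neq1$ for some $\beta$. Choose an integral weight on which $\beta$ takes the value $1$, and a character $\eta$ with this weight. Put $\eta'=\eta z^{-\beta^\vee}$, so that $\eta'(x_0)\ne\eta(x_0)$. Apply \eqref{local} to $\delta=z^\lambda\eta^j$ and the reflection $w=s_\beta$. By linearity, for every polynomial $h$ and every $\lambda\in X$,
\[
\int_Uz^\lambda\,h(\eta)\,d\mu=\int_Uz^{s_\beta\lambda}\,h(\eta')\,d\mu .
\]
Let $h_0$ be the polynomial of degree one with $h_0(\eta(x_0))=1$ and $h_0(\eta'(x_0))=0$. On a small ball $U_0$ around $x_0$, both $h_0(\eta)-1$ and $h_0(\eta')$ are power series of Gauss norm less than $1$. Take $h=h_0^{p^n}$ and let $n\to\infty$. Then $h(\eta)\to1$ and $h(\eta')\to0$ in the Gauss norm.

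We conclude that $\int_Uz^\lambda\,d\mu=0$ for all $\lambda\in X$ and all compact open $U\subset U_0$. So the Amice transform of $\mu|_{U_0}$ vanishes at all locally algebraic characters. These are Zariski dense by \ref{good}, and therefore $\mu|_{U_0}=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $Y=\frt^{\rm an}\times_{\WT_Z}\cT_Z$. This is a smooth rigid space with $\Gamma(Y)^W=\Gamma(\frZ_G)$. Let $q:\cT_T\to Y$ send a character to its weight and its restriction to $Z(K)$.

The map $q$ has sections over finite \'etale covers of affinoids. Indeed, let $(\nu,\chi)\in Y(A)$. The character $\exp\circ\,\nu\circ\log$ is defined on a small compact open subgroup $U\subset T(K)$, and it agrees with $\chi$ on $U\cap Z(K)$. The resulting character of $U\cdot Z(K)$ extends to $T(K)$ by \ref{characters}.

In particular $q^*$ is injective. For $F\in\Gamma(\frZ_G)$ we have $((\theta,\omega)^*F)_T=q^*F$ by \ref{omega}. So $(\theta,\omega)^*$ is injective.

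Now let $f\in\Gamma(\frX_G)$. Two points in a fiber of $q$ differ by a smooth character trivial on $Z(K)$. By Lemma \ref{lem:support} and \ref{descent}, $f_T=q^*F$ for some $F\in\Gamma(Y)$. We have $w\cdot q(\phi z^\lambda)=q(\phi z^{w\lambda})$. So by Lemma \ref{lem:sym}, $q^*(w^*F-F)$ vanishes at all locally algebraic characters, and hence $F$ is $W$-invariant. Thus $F\in\Gamma(\frZ_G)$, and $f=(\theta,\omega)^*F$ by Proposition \ref{prop:inj}.
\end{proof}

\begin{cor}\label{cor:components}
The map $D\mapsto\omega(D)|_{Z(K)_\tors}$ induces a bijection between the connected components of $\frX_G$ and $\Hom(Z(K)_\tors,E^\times)$.
\end{cor}

\begin{proof}
Open and closed substacks correspond to idempotent global functions. We have $\frZ_G\cong\WT_{G_{\rm der}}\times\cT_Z$, and the first factor is an affine space. The space $\cT_Z$ is a disjoint union of products of a polydisc and a torus, one for each character of $Z(K)_\tors$. These characters are $E$-valued, because $Z(K)\subset T(L)$ and $E$ contains $L$.
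\end{proof}

\section{Comparison with the Bernstein center}\label{sec:Bernstein}

We no longer assume that $G$ is quasi-split. Recall that $G$ is {\it sufficiently isotropic} if every $K$-simple factor of its derived group is isotropic. We give $\Gamma(\frX_G)$ the Fr\'echet topology of $\Gamma(\frZ_G)$.

\begin{cor}\label{cor:Bernstein}
If $G$ is sufficiently isotropic, there is an injective homomorphism $\cC_{G(K)}\to\Gamma(\frX_G)$ with dense image, which is bijective on idempotents. So the blocks of the category of solid locally analytic representations of $G(K)$ correspond bijectively to the connected components of $\frX_G$.
\end{cor}

\begin{proof}
By \cite[Thm.~2.2.2]{LSW}, $\cC_{G(K)}$ is the center of $D^{\rm la}(G(K),E)$. Let $\frg$ and $\mathfrak z$ be the $\Qp$-Lie algebras of $G(K)$ and $Z(K)$, and let $U(-,E)$ denote the closure of the enveloping algebra in the distribution algebra. By \cite[2.2.1]{Koh}, applied to $\Res_{K/\Qp}G$, the center is
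\[
U(\frg,E)^{\frg}\,\widehat\otimes_{U(\mathfrak z,E)}\,D^{\rm la}(Z(K),E).
\]
The Harish-Chandra isomorphism identifies $U(\frg,E)^\frg$ with $\Gamma(\WT_G)$ \cite[\S2.1]{Koh}. It is compatible with $U(\mathfrak z,E)=\Gamma(\WT_Z)$, since the half sum of the positive roots vanishes on $\mathfrak z$.

Write $Z(K)=Z_0\times\Z^s$ with $Z_0$ compact. By the Amice transform, the center is then the ring of those functions on $\frZ_G$ which are Laurent polynomials in the $s$ unramified coordinates. This subring is dense and contains all idempotents. Now apply Theorem \ref{thm:main}.
\end{proof}

For $G=\GL_n$ this homomorphism differs from the one in \cite[\S6]{LSW} only by a normalizing automorphism of $\frZ_G$, which shifts the weights and twists the central character by $\vep^{n(n-1)/2}$.

\begin{thebibliography}{CMQ}

\bibitem[Aok]{Aok} K.~Aoki, {\it Crystalline lifts of semisimple $G$-valued Galois representations with fixed determinant}, arXiv:2501.00259.

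\bibitem[BG]{BG} R.~Bellovin and T.~Gee, {\it $G$-valued local deformation rings and global lifts}, Algebra Number Theory 13 (2019).

\bibitem[Ber]{Ber} L.~Berger, {\it Construction de $(\varphi,\Gamma)$-modules: repr\'esentations $p$-adiques et $B$-paires}, Algebra Number Theory 2 (2008).

\bibitem[Bir]{Bir} C.~Birkbeck, {\it On the $p$-adic Langlands correspondence for algebraic tori}, J. Th\'eor. Nombres Bordeaux 32 (2020).

\bibitem[Bor]{Bor} A.~Borel, {\it Automorphic $L$-functions}, Proc. Sympos. Pure Math. 33, part 2 (1979).

\bibitem[BT]{BT} A.~Borel and J.~Tits, {\it \'El\'ements unipotents et sous-groupes paraboliques de groupes r\'eductifs I}, Invent. Math. 12 (1971).

\bibitem[BHS]{BHS} C.~Breuil, E.~Hellmann and B.~Schraen, {\it A local model for the trianguline variety and applications}, Publ. Math. IH\'ES 130 (2019).

\bibitem[CMQ]{CMQ} A.~Conti, M.~Moakher and J.~Quast, {\it The trianguline variety for reductive groups}, arXiv:2607.02215.

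\bibitem[dJ]{dJ} A.~J.~de Jong, {\it Crystalline Dieudonn\'e module theory via formal and rigid geometry}, Publ. Math. IH\'ES 82 (1995).

\bibitem[DPS]{DPS} G.~Dospinescu, V.~Pa\v sk\=unas and B.~Schraen, {\it Infinitesimal characters in arithmetic families of Galois representations}, arXiv:2012.01041.

\bibitem[EGH]{EGH} M.~Emerton, T.~Gee and E.~Hellmann, {\it An introduction to the categorical $p$-adic Langlands program}, arXiv:2210.01404.

\bibitem[FS]{FS} L.~Fargues and P.~Scholze, {\it Geometrization of the local Langlands correspondence}, arXiv:2102.13459.

\bibitem[GR]{GR} O.~Gabber and L.~Ramero, {\it Almost ring theory}, Lecture Notes in Math. 1800, Springer, 2003.

\bibitem[Ked]{Ked} K.~Kedlaya, {\it Slope filtrations for relative Frobenius}, Ast\'erisque 319 (2008).

\bibitem[KPX]{KPX} K.~Kedlaya, J.~Pottharst and L.~Xiao, {\it Cohomology of arithmetic families of $(\varphi,\Gamma)$-modules}, J. Amer. Math. Soc. 27 (2014).

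\bibitem[Koh]{Koh} J.~Kohlhaase, {\it Invariant distributions on $p$-adic analytic groups}, Duke Math. J. 137 (2007).

\bibitem[Lan]{Lan} R.~P.~Langlands, {\it Representations of abelian algebraic groups}, Pacific J. Math. 181 (1997).

\bibitem[LSW]{LSW} D.~Le, M.~Strauch and Z.~Wang, {\it Block decompositions in the $p$-adic Langlands correspondence}, arXiv:2610.07648.

\bibitem[Lin]{Lin} Z.~Lin, {\it A Deligne--Lusztig type correspondence for tame $p$-adic groups}, arXiv:2306.02093.

\bibitem[Liu]{Liu} R.~Liu, {\it Cohomology and duality for $(\varphi,\Gamma)$-modules over the Robba ring}, Int. Math. Res. Not. (2008).

\bibitem[Mik]{Mik} Y.~Mikami, {\it Geometric properties of the analytic Emerton--Gee stack}, arXiv:2610.38115.

\bibitem[PQ]{PQ} V.~Pa\v sk\=unas and J.~Quast, {\it On local Galois deformation rings: generalised reductive groups}, arXiv:2404.14622.

\bibitem[Pat]{Pat} S.~Patrikis, {\it Variations on a theorem of Tate}, Mem. Amer. Math. Soc. 258 (2019).

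\bibitem[SW]{SW} P.~Scholze and J.~Weinstein, {\it Berkeley lectures on $p$-adic geometry}, Ann. of Math. Studies 207, Princeton, 2020.

\bibitem[St]{St} R.~Steinberg, {\it Endomorphisms of linear algebraic groups}, Mem. Amer. Math. Soc. 80 (1968).

\bibitem[Val]{Val} P.~Valabrega, {\it A few theorems on completion of excellent rings}, Nagoya Math. J. 61 (1976).

\bibitem[Vin]{Vin} \`E.~B.~Vinberg, {\it The Weyl group of a graded Lie algebra}, Izv. Akad. Nauk SSSR Ser. Mat. 40 (1976).

\bibitem[Wu]{Wu} Z.~Wu, {\it Geometric translations of $(\varphi,\Gamma)$-modules for $\GL_2(\Qp)$}, arXiv:2405.16637.

\end{thebibliography}

\end{document}
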